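\documentclass{amsart}
\usepackage{amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{problem}[lem]{Problem}

\begin{document}

\title{The large sieve for Legendre symbols and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quadratic large sieve for prime moduli. We show that the sum of $|\sum_{p\le N}a_p(\frac dp)|^2$ over square-free $d\le M$ is $O((M\log\log 3M+N)\sum|a_p|^2)$. The best earlier bound loses a full logarithm when $M=N$. We also prove the converse inequality in the critical range: if the coefficients are supported on $N<p\le 2N$, then the sum over square-free $|d|\le CN$ has exact order $N\sum|a_p|^2$, whatever the coefficients are. Finally, the Legendre symbols of all odd primes up to $N$ are linearly independent on the integers $|d|\le N\sqrt{\log N}$. The results are unconditional. The main new tool is a way of writing the dual sum produced by Poisson summation as a sum of squares when the primes run over a long range.
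\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $\chi_p=(\frac{\cdot}{p})$ be its Legendre symbol. To a finitely supported sequence $a=(a_p)$ of complex numbers, indexed by odd primes, we attach
\[
A(d)=\sum_p a_p\chi_p(d),\qquad \|a\|^2=\sum_p|a_p|^2 .
\]
The symbol $\sum^\flat$ denotes a sum over square-free integers, which are positive unless a condition on their absolute value is displayed. If the $\chi_p$ with $p\le N$ were orthogonal on $[1,M]$, then $\sum^\flat_{d\le M}|A(d)|^2$ would have order $M\|a\|^2$. The analogy with the classical large sieve suggests that this is close to the truth as soon as $M$ is about as large as $N$. There are two inequalities to prove.

\begin{problem}\label{problem}
\textup{(a)} For $a$ supported on $p\le N$, is $\sum^\flat_{d\le M}|A(d)|^2\ll(M+N)\|a\|^2$?

\textup{(b)} When $M$ is a large constant multiple of $N$, is there a lower bound of the same order that holds for every $a$ supported on primes of size $N$?
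\end{problem}

The study of the upper bound goes back to Elliott \cite{Elliott}, whose argument gives, in dual form,
\begin{equation}\label{elliott}
\sum_{2<p\le N}\Bigl|\sum_{d\le M}c_d\leg dp\Bigr|^2\ll\bigl(N+M^2\log 2M\bigr)\sum_{d_1d_2=\square}|c_{d_1}c_{d_2}| .
\end{equation}
After work of Jutila \cite{Jutila} and others, Heath-Brown \cite{HB} obtained (a) with an extra factor $(MN)^\eps$, for all odd square-free moduli. Very recently, Jiang, Lau and Tang \cite[Theorem 1.1]{JLT} removed this factor when the modulus and the variable $d$ are both confined to dyadic intervals. On initial intervals they obtain the constant $M\log N+N\log M$ \cite[Corollary 1.3]{JLT}. They also announce \cite[Remark 1.4]{JLT} that for general square-free moduli the true order of the constant at $M=N$ is $M\sqrt{\log M}$. Thus (a) fails if composite moduli are admitted, and any substantial further improvement has to use the restriction to primes. To our knowledge, none has been obtained.

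Much less has been written about (b). The examples in \cite[Section 4]{JLT} show that the upper bound is attained by some sequences, while (b) asks for it to be attained by all. Opening the square and applying the P\'olya--Vinogradov inequality gives a lower bound only when $M$ exceeds a large multiple of $N^2$, even if $d$ is allowed to run over all integers.

\subsection{Statement of the results}
We answer (b) affirmatively, and we answer (a) up to a double logarithm.

\begin{thm}\label{thm-upper}
Let $M,N\ge1$. For all complex numbers $a_p$,
\[
\sumf_{d\le M}\Bigl|\sum_{2<p\le N}a_p\leg dp\Bigr|^2\ll\bigl(M\log\log 3M+N\bigr)\sum_{2<p\le N}|a_p|^2 .
\]
\end{thm}

In particular, the bound in (a) holds whenever $N\ge M\log\log 3M$, and the loss of $\sqrt{\log M}$ mentioned above does not occur for prime moduli. At $M=N$, a single prime shows that Theorem \ref{thm-upper} is sharp apart from the factor $\log\log 3M$. We do not know how to remove this factor, so part (a) is not completely settled here.

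\begin{thm}\label{thm-converse}
There is an absolute constant $C$ such that, for all $N\ge1$ and all sequences $a$ supported on the odd primes in $(N,2N]$,
\[
\sumf_{0<|d|\le CN}\Bigl|\sum_{p}a_p\leg dp\Bigr|^2\asymp N\sum_p|a_p|^2 ,
\]
with absolute implied constants.
\end{thm}

So all the singular values of this matrix of Legendre symbols have order $\sqrt N$. Both signs of $d$ are used in order to separate the primes $p\equiv1$ and $p\equiv 3\pmod 4$; for a single class, positive $d$ suffice. If we ask only for linear independence, we can take all primes up to $N$ at once.

\begin{thm}\label{thm-indep}
Let $N\ge3$. The characters $\chi_p$ with $2<p\le N$ are linearly independent as functions on the integers $|d|\le N\sqrt{\log N}$.
\end{thm}

By counting dimensions, the range in Theorem \ref{thm-indep} cannot be shortened by more than a factor $O((\log N)^{3/2})$.

The upper bound has two consequences for averages over primes. The first replaces $M^2\log 2M$ in Elliott's inequality by $M\log\log 3M$.

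\begin{cor}\label{cor-elliott}
For $M,N\ge1$ and all complex numbers $c_d$,
\[
\sum_{2<p\le N}\Bigl|\sum_{d\le M}c_d\leg dp\Bigr|^2\ll\bigl(N+M\log\log 3M\bigr)\sum_{d_1d_2=\square}|c_{d_1}c_{d_2}| .
\]
\end{cor}

The second comes from the main step of the proof. On a logarithmic scale, it recovers the full saving due to the sparsity of the primes.

\begin{cor}\label{cor-log}
Let $\eps>0$, $M\ge1$ and $X\ge\max(2,M^{1+\eps})$. Then
\[
\sum_{X<p\le X^2}\frac1p\,\Bigl|\sumf_{d\le M}c_d\leg dp\Bigr|^2\ll_\eps\sumf_{d\le M}|c_d|^2 .
\]
\end{cor}

Taking $c$ supported at $d=1$ shows that this has the best possible order. The exponent $1+\eps$ cannot be replaced by $1-\eps$, as one sees by taking $c_d=\chi_q(d)$ for a prime $q\in(X,2X]$.

Our starting point is the idea of Jiang, Lau and Tang \cite{JLT} of applying Poisson summation with a weight that is the negative of its own Fourier transform and becomes positive when summed over square multiples. It refines the cancellation of square terms in \cite{HB}. Lemmas \ref{lem-weight} and \ref{lem-duality} below are simplified versions, for prime moduli, of \cite[Proposition 2.1 and Lemma 2.2]{JLT}. In \cite{JLT} the two moduli in the dual sum are separated by a Gaussian, on a dyadic range. We separate them instead by averaging over the length of the original sum against a Fej\'er kernel, and this costs only a constant on arbitrarily long ranges of primes. We then use a dyadic decomposition of Rademacher--Menshov type, familiar from the theory of triangular truncation \cite{KP}. For the lower bounds, we let the length of the sum depend on one of the two primes.

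\subsection{Structure of the paper}
Section \ref{sec-prelim} constructs the weight and proves the duality formula. Theorem \ref{thm-indep} is proved in Section \ref{sec-indep}. In Section \ref{sec-upper} we deduce Theorem \ref{thm-upper} from an estimate for long ranges of primes, Theorem \ref{thm-block}, whose proof occupies Section \ref{sec-block}. Theorem \ref{thm-converse} is proved in Section \ref{sec-converse}, and the corollaries in Section \ref{sec-cor}. Throughout, $p$ and $q$ denote odd primes, $x_+=\max(x,0)$, and implied constants are absolute unless indicated otherwise.

\section{Quadratic Gauss sums and a duality formula}\label{sec-prelim}

\subsection{The functional equation and Poisson summation}
Let $p\ne q$ and $p\equiv q\pmod4$. Then $\chi=\chi_p\chi_q$ is a real, even, primitive character modulo $pq$, and its Gauss sum is $\sqrt{pq}$. Hence (see \cite[Chapters 2 and 9]{Davenport}) the function $\Lambda(s,\chi)=(pq/\pi)^{s/2}\Gamma(s/2)L(s,\chi)$ is entire and
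\begin{equation}\label{FE}
\Lambda(s,\chi)=\Lambda(1-s,\chi).
\end{equation}
For a Schwartz function $g$, put $\widehat g(y)=\int_\R g(x)e^{-2\pi ixy}\,dx$. Poisson summation gives, for $Y>0$,
\begin{equation}\label{poisson}
\sum_{d\in\Z}\chi(d)\,g\Bigl(\frac dY\Bigr)=\frac{Y}{\sqrt{pq}}\sum_{k\in\Z}\chi(k)\,\widehat g\Bigl(\frac{kY}{pq}\Bigr).
\end{equation}

\subsection{A positive weight}
Define
\[
H(s)=(2s-1)\,\Gamma\Bigl(\frac{1+s}2\Bigr)\Gamma\Bigl(1-\frac s2\Bigr),\qquad F(s)=\pi^{-s/2}\,\Gamma\Bigl(\frac s2\Bigr)H(s).
\]
Then $H(1-s)=-H(s)$. The function $F$ is holomorphic for $0<\re s<2$ and decays exponentially on vertical lines. For $x>0$ we put
\[
f(x)=\frac1{2\pi i}\int_{(3/2)}F(s)x^{-s}\,ds,\qquad \phi(x)=\sum_{j\ge1}f(j^2x).
\]
The series converges absolutely, since $f(x)\ll x^{-3/2}$. Let $\xi(w)=\frac12w(w-1)\pi^{-w/2}\Gamma(w/2)\zeta(w)$. By the duplication formula,
\begin{equation}\label{Z}
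Z(s):=s\,\zeta(2s)F(s)=2\sqrt\pi\,\Bigl(\frac{\sqrt\pi}2\Bigr)^s\xi(2s)\,\Gamma\Bigl(1-\frac s2\Bigr).
\end{equation}
This function is holomorphic for $\re s<2$ and also decays exponentially on vertical lines.

\begin{lem}\label{lem-weight}
The function $\phi$ is positive, decreasing and integrable on $(0,\infty)$. With $\phi(0)=Z(0)$, we have
\begin{equation}\label{mellin}
\phi(x)=\frac1{2\pi i}\int_{(3/2)}Z(s)x^{-s}\frac{ds}s=\phi(0)+\frac1{2\pi i}\int_{(-1)}Z(s)x^{-s}\frac{ds}s .
\end{equation}
\end{lem}

\begin{proof}
The first equality in \eqref{mellin} follows by summing over $j$ under the integral, and the second by moving the contour.

Riemann's formula states that $\xi(w)=\int_0^\infty J(u)u^{w-1}\,du$ for all $w$, where $J$ is strictly positive and decays rapidly at $0$ and $\infty$; see \cite[Section 10.1]{Titchmarsh} or \cite[Lemma 3.1]{JLT}. Let $\nu$ be the image of the measure $2\sqrt\pi\,J(u)u^{-1}e^{-v}\,du\,dv$ on $(0,\infty)^2$ under the map $(u,v)\mapsto\frac12\sqrt\pi\,u^2v^{-1/2}$. Then $\nu$ is a finite positive measure on $(0,\infty)$, with full support and no atoms. By \eqref{Z}, we have $\int t^s\,d\nu(t)=Z(s)$ for $\re s<2$.

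The continuous function $x\mapsto\nu((x,\infty))$ therefore has Mellin transform $Z(s)/s$ for $0<\re s<2$. By Mellin inversion it equals $\phi(x)$. This proves that $\phi$ is positive and decreasing, with integral $Z(1)$.
\end{proof}

\subsection{The duality formula}
For $Y>0$, put
\[
S_{p,q}(Y)=\sumf_{r\ge1}\chi_p(r)\chi_q(r)\,\phi\Bigl(\frac rY\Bigr),\qquad
E_{p,q}(Y)=\frac{S_{p,q}(Y)}{Y}+\frac{S_{p,q}(pq/Y)}{\sqrt{pq}} .
\]
By Lemma \ref{lem-weight},
\begin{equation}\label{trivial}
|S_{p,q}(Y)|\le\sum_{r\ge1}\phi\Bigl(\frac rY\Bigr)\le Y\int_0^\infty\phi(x)\,dx\ll Y .
\end{equation}

\begin{lem}\label{lem-duality}
Let $p\ne q$ and $p\equiv q\pmod 4$. If $Y,Y'>0$ and $YY'=pq$, then
\[
\frac{S_{p,q}(Y)}{\sqrt Y}+\frac{S_{p,q}(Y')}{\sqrt{Y'}}\ll\bigl(\sqrt Y+\sqrt{Y'}\bigr)\Bigl(\frac1{p^2}+\frac1{q^2}\Bigr).
\]
\end{lem}

\begin{proof}
Let $\chi=\chi_p\chi_q$ and $\Sigma(Y)=\sum_{d\ge1}\chi(d)f(d/Y)$. We insert the definition of $f$ and move the contour to $\re s=1/2$, which gives
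\[
\frac{\Sigma(Y)}{\sqrt Y}=\frac{(pq)^{-1/4}}{2\pi i}\int_{(1/2)}\Lambda(s,\chi)H(s)\Bigl(\frac Y{\sqrt{pq}}\Bigr)^{s-1/2}ds .
\]
Replacing $s$ by $1-s$, and using \eqref{FE} and $H(1-s)=-H(s)$, we obtain
\[
\frac{\Sigma(Y)}{\sqrt Y}+\frac{\Sigma(Y')}{\sqrt{Y'}}=0 .
\]
Now write $d=rj^2$ with $r$ square-free. Then $\chi(d)=\chi(r)$ if $(j,pq)=1$, and $\chi(d)=0$ otherwise. By inclusion and exclusion,
\[
\Sigma(Y)=S_{p,q}(Y)-S_{p,q}\Bigl(\frac Y{p^2}\Bigr)-S_{p,q}\Bigl(\frac Y{q^2}\Bigr)+S_{p,q}\Bigl(\frac Y{p^2q^2}\Bigr).
\]
By \eqref{trivial}, the last three terms are $O(Y(p^{-2}+q^{-2}))$. The same applies to $Y'$.
\end{proof}

\begin{lem}\label{lem-error}
Let $P\ge1$, and let $a$ be supported on primes in $(P^{1/3},P]$ that lie in a single class modulo $4$. Then, for every $Y>0$,
\[
\sum_{p,q}|a_pa_qE_{p,q}(Y)|\ll\Bigl(1+\frac PY\Bigr)\|a\|^2 .
\]
\end{lem}

\begin{proof}
By \eqref{trivial}, $E_{p,p}(Y)\ll1+P/Y$. For $p\ne q$, Lemma \ref{lem-duality} gives $E_{p,q}(Y)\ll(1+P/Y)(p^{-2}+q^{-2})$. It remains to note that, by the Cauchy--Schwarz inequality,
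\[
\sum_p\frac{|a_p|}{p^2}\sum_q|a_q|\le\|a\|^2\Bigl(\sum_{n>P^{1/3}}\frac1{n^4}\Bigr)^{1/2}P^{1/2}\ll\|a\|^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm-indep}}\label{sec-indep}

For $N<5$ there is only one character, so we assume $N\ge5$. Let
\[
g(x)=(4\pi x^2-1)e^{-\pi x^2}.
\]
This function is even, satisfies $\widehat g=-g$, and is positive and decreasing on $[1,\infty)$. We claim that, for $p\ne q$,
\begin{equation}\label{exact}
\sum_{d\in\Z}\chi_p(d)\chi_q(d)\Bigl(\frac{g(d/q)}{\sqrt q}+\frac{g(d/p)}{\sqrt p}\Bigr)=0 .
\end{equation}
If $p\equiv q\pmod4$, this is \eqref{poisson} with $Y=q$. Otherwise the summand is an odd function of $d$.

For the diagonal, ordinary Poisson summation gives $\sum_{d\in\Z}g(d)=0$ and
\[
\sum_{p\nmid d}g\Bigl(\frac dp\Bigr)=\sum_{d\in\Z}g\Bigl(\frac dp\Bigr)=p\Bigl(1-2\sum_{k\ge1}g(kp)\Bigr)\ge\sqrt p .
\]
The inequality holds because $p\ge 3$ and $\sum_{k\ge3}g(k)<10^{-9}$.

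Let $a$ be supported on $p\le N$, and put $G(d)=\sum_qa_qq^{-1/2}g(d/q)\chi_q(d)$. Multiplying by $a_p\overline{a_q}$ and summing over $p$ and $q$, we find that
\begin{equation}\label{commutator}
\re\sum_{d\in\Z}A(d)\overline{G(d)}\ge\|a\|^2 .
\end{equation}

Suppose that $A(d)=0$ for $|d|\le uN$, where $u=\sqrt{\log N}>1$. There are at most $N/2$ odd primes up to $N$. So for $|d|>uN$ the Cauchy--Schwarz inequality gives
\[
|A(d)G(d)|\le\frac N{2\sqrt3}\,g\Bigl(\frac dN\Bigr)\|a\|^2 .
\]
Moreover,
\[
\int_u^\infty g(x)\,dx=2ue^{-\pi u^2}+\int_u^\infty e^{-\pi x^2}dx\le\Bigl(2u+\frac16\Bigr)N^{-\pi}.
\]
The left side of \eqref{commutator} is therefore at most $\|a\|^2$ times
\[
\frac N{\sqrt3}\Bigl(g(u)+N\int_u^\infty g(x)\,dx\Bigr)\le\frac{N^{1-\pi}}{\sqrt3}\Bigl(4\pi\log N+2N\sqrt{\log N}+\frac N6\Bigr).
\]
The last expression is decreasing for $N\ge5$, and it is less than $0.63$ at $N=5$. Hence $a=0$. \qed

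\section{Proof of Theorem \ref{thm-upper}}\label{sec-upper}

The proof rests on the following estimate, which is established in Section \ref{sec-block}. Its point is that no power of $\log R$ is lost, although the primes fill about $\log R$ dyadic intervals.

\begin{thm}\label{thm-block}
Let $P\ge1$, $R\ge2$ and $K>0$, and let $a$ be supported on the odd primes in $(P/R,P]$. Then
\[
\sumf_{k\le K}\Bigl|\sum_p\frac{a_p\chi_p(k)}{\sqrt p}\Bigr|^2\ll\Bigl(1+\frac{KR^4}P\Bigr)\|a\|^2 .
\]
\end{thm}

Taking $R=2$ and replacing $a_p$ by $a_p\sqrt p$, we get
\begin{equation}\label{dyadic}
\sumf_{k\le K}\Bigl|\sum_{P/2<p\le P}a_p\chi_p(k)\Bigr|^2\ll(K+P)\|a\|^2 .
\end{equation}

We turn to Theorem \ref{thm-upper}. After enlarging $M$ by a factor of at most $2$, we may assume that $M=2^n$ with $n\ge1$. By the triangle inequality, we may treat separately the ranges $p\le M^{1/3}$, $M^{1/3}<p\le M$ and $p>M$.

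In the first range, we extend the sum to all $d\le M$ and use the bound $|\sum_{d\le M}\chi_p(d)\chi_q(d)|\le pq$ for $p\ne q$. The sum is then at most
\[
M\|a\|^2+\Bigl(\sum_{p\le M^{1/3}}p|a_p|\Bigr)^2\le2M\|a\|^2 .
\]
In the third range, we apply \eqref{dyadic} with $K=M$ and $P=2^i$ for $M<2^i\le2N$. Minkowski's inequality gives the bound $O((\sum_i2^{i/2})^2\|a\|^2)=O(N\|a\|^2)$.

We may thus assume that $a$ is supported on $(M^{1/3},M]$, and on a single class modulo $4$. Put $b_p(k)=a_pp^{-1/2}\chi_p(k)$. By Lemmas \ref{lem-weight} and \ref{lem-error},
\begin{equation}\label{reduction}
\phi(1)\sumf_{d\le M}|A(d)|^2\le\sum_{p,q}a_p\overline{a_q}\,S_{p,q}(M)=-MD+O(M\|a\|^2),
\end{equation}
where $D$ is the dual sum
\[
D=\sumf_{k\ge1}\ \sum_{p,q}b_p(k)\overline{b_q(k)}\,\phi\Bigl(\frac{kM}{pq}\Bigr).
\]

For an integer $i\ge0$, let
\[
B_i(k;s)=\sum_{2^{i-1}<p\le2^i}b_p(k)\Bigl(\frac p{2^i}\Bigr)^s,\qquad B_i(k)=B_i(k;0).
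\]
These sums vanish for $i>n$. Let $\kappa(k)\ge0$ be the integer with $2^{\kappa(k)-1}<k\le2^{\kappa(k)}$. If $2^{i-1}<p\le2^i$ and $2^{j-1}<q\le2^j$, then
\begin{equation}\label{delta}
\frac{kM}{pq}=2^\delta\cdot\frac k{2^{\kappa(k)}}\cdot\frac{2^i}p\cdot\frac{2^j}q,\qquad\text{where }\delta=\kappa(k)+n-i-j .
\end{equation}
We write $D=\phi(0)D_1+D_2$, where
\[
D_1=\sumf_{k\ge1}\ \sum_{i+j\ge\kappa(k)+n}B_i(k)\overline{B_j(k)} .
\]
Thus $D_2$ is the sum $D$ with $\phi(kM/pq)$ replaced by $\phi(kM/pq)-\phi(0)$ in the terms having $\delta\le0$.

\subsection{Estimate of $D_2$}
Fix $\delta\in\Z$. Let $\sigma=-1$ if $\delta\le0$, and $\sigma=3/2$ if $\delta>0$. By \eqref{mellin} and \eqref{delta}, the terms with this value of $\delta$ contribute
\[
\ll2^{-\delta\sigma}\int_{(\sigma)}|Z(s)|\sum_{i,j\le n}\ \sumf_{\kappa(k)=i+j+\delta-n}\bigl(|B_i(k;s)|^2+|B_j(k;\overline s)|^2\bigr)\,|ds| .
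\]
For fixed $i$, distinct values of $j\le n$ give disjoint ranges of $k$, all contained in $k\le2^{i+\delta}$. The same is true with $i$ and $j$ interchanged. By Theorem \ref{thm-block} with $R=2$, uniformly for $\re s=\sigma$,
\[
\sum_{i\le n}\ \sumf_{k\le2^{i+\delta}}|B_i(k;s)|^2\ll(1+2^\delta)\|a\|^2 .
\]
Summing over $\delta$, we conclude that
\begin{equation}\label{D2}
D_2\ll\Bigl(\sum_{\delta\le0}2^\delta+\sum_{\delta>0}2^{-\delta/2}\Bigr)\|a\|^2\ll\|a\|^2 .
\end{equation}

\subsection{Estimate of $D_1$}
By a \emph{block} we mean a set of integers $I=\{l2^h,\dots,(l+1)2^h-1\}$ with $l,h\ge0$. A \emph{square} is a product $I\times J$ of two blocks with $|I|=|J|$. Any two squares are nested or disjoint. We put $B_I(k)=\sum_{i\in I}B_i(k)$.

Fix $k$ and let $T=\kappa(k)+n\ge1$. Call a square $I\times J$ \emph{admissible} if
\begin{equation}\label{admissible}
\min I+\min J\ge T+3(|I|-1).
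\end{equation}
Every admissible square lies in the region $i+j\ge T$, and every point of this region is itself an admissible square. A sufficiently large square containing a given point has $\min I=\min J=0$, and so is not admissible. Hence the maximal admissible squares partition the region.

If $I\times J$ is maximal, then the square of twice the side containing it is not admissible. It follows that
\[
T+3|I|-3\le\min I+\min J<T+8|I|-3 .
\]
Since $\min J$ is a multiple of $|I|$, each block $I$ is the first factor of at most five maximal squares. Likewise, it is the second factor of at most five.

A square contributes to $D_1$ only if $\min I\le n$ and $\min J\le n$. In that case \eqref{admissible} gives $\min I\ge\kappa(k)+3(|I|-1)$, so that
\[
|I|\le2n\qquad\text{and}\qquad k\le K_I:=2^{\min I-3|I|+3}.
\]
The same holds for $J$. Using $2|B_IB_J|\le|B_I|^2+|B_J|^2$ and summing over $k$, we obtain
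\[
|D_1|\le5\sum_{|I|\le2n}\ \sumf_{k\le K_I}|B_I(k)|^2 .
\]

The primes in $B_I(k)$ lie in $(P/R,P]$, where $P=2^{\max I}$ and $R=2^{|I|}$. For these values, $K_IR^4/P=16$. By Theorem \ref{thm-block}, the inner sum is therefore $O(\sum_{P/R<p\le P}|a_p|^2)$. Each prime occurs for exactly one block of each length, and there are $O(\log2n)$ lengths. Thus
\begin{equation}\label{D1}
D_1\ll(\log2n)\|a\|^2 .
\end{equation}

\subsection{Conclusion of the proof}
We insert \eqref{D2} and \eqref{D1} into \eqref{reduction}. As $\log2n\ll\log\log3M$, the primes in $(M^{1/3},M]$ contribute $O(M(\log\log3M)\|a\|^2)$. Together with the bounds for the other two ranges, this proves Theorem \ref{thm-upper}, subject to Theorem \ref{thm-block}. \qed

\section{Proof of Theorem \ref{thm-block}}\label{sec-block}

The Cauchy--Schwarz inequality bounds the left side by $KP\|a\|^2$, which suffices if $R\ge P^{1/2}$. We therefore assume that $R<P^{1/2}$. We may also assume that $a$ is supported on a single class modulo $4$, so that Lemma \ref{lem-error} applies. Put
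\[
L=\log P,\qquad m=\log R,\qquad x_p=\log p,\qquad Y_0=\frac{P^2}{KR^4},
\]
and let $\alpha_p=a_pe^{(x_p-L)/m}$. On the support of $a$ we have $L-m<x_p\le L$, and so $|\alpha_p|\le|a_p|$. For $s>0$ and $x\in\R$, define
\[
w_s(x)=\frac{e^{-s/m}}{m^2}\,(s-|x|)_+ .
\]

We take the definition of $E_{p,q}(Y)$ at $Y=Y_0e^s$ and multiply it by $\alpha_p\overline{\alpha_q}\,w_s(x_p-x_q)$. Summing over $p,q$ and integrating over $s>0$, we get $\mathcal I_1+\mathcal I_2=\mathcal E$, where
\begin{align*}
\mathcal I_1&=\int_0^\infty\sum_{p,q}\alpha_p\overline{\alpha_q}\,w_s(x_p-x_q)\,\frac{S_{p,q}(Y_0e^s)}{Y_0e^s}\,ds,\\
\mathcal I_2&=\int_0^\infty\sum_{p,q}\frac{\alpha_p\overline{\alpha_q}}{\sqrt{pq}}\,w_s(x_p-x_q)\,S_{p,q}\Bigl(\frac{pq}{Y_0e^s}\Bigr)ds,\\
\mathcal E&=\int_0^\infty\sum_{p,q}\alpha_p\overline{\alpha_q}\,w_s(x_p-x_q)\,E_{p,q}(Y_0e^s)\,ds .
\end{align*}
All sums and integrals converge absolutely, by \eqref{trivial}. We have $0\le w_s(x)\le m^{-2}se^{-s/m}$, and the right side has integral $1$ over $s>0$. So Lemma \ref{lem-error} gives
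\begin{equation}\label{Ebound}
\mathcal E\ll\Bigl(1+\frac P{Y_0}\Bigr)\|a\|^2=\Bigl(1+\frac{KR^4}P\Bigr)\|a\|^2 .
\end{equation}
We now show that $\mathcal I_1$ and $\mathcal I_2$ are both integrals of squares.

\subsection{The original sum}
The quantity $(s-|x_p-x_q|)_+$ is the measure of the set of $y\in\R$ for which both $x_p$ and $x_q$ lie in $(y,y+s]$. Hence
\[
\mathcal I_1=\int_0^\infty\frac{e^{-s/m}}{m^2Y_0e^s}\sumf_{r\ge1}\phi\Bigl(\frac r{Y_0e^s}\Bigr)\int_\R\Bigl|\sum_{y<x_p\le y+s}\alpha_p\chi_p(r)\Bigr|^2dy\,ds .
\]
Since $\phi$ is positive, $\mathcal I_1\ge0$.

\subsection{The dual sum}
Opening $S_{p,q}$, we have
\[
\mathcal I_2=\sumf_{k\ge1}\ \sum_{p,q}\frac{\alpha_p\overline{\alpha_q}\,\chi_p(k)\chi_q(k)}{\sqrt{pq}}\int_0^\infty w_s(x_p-x_q)\,\phi\Bigl(\frac{kY_0e^s}{pq}\Bigr)ds .
\]
In the integral we substitute $s=x_p+x_q-2z$. The argument of $\phi$ becomes $kY_0e^{-2z}$, which no longer involves $p$ or $q$. Also,
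\[
(s-|x_p-x_q|)_+=2\bigl(\min(x_p,x_q)-z\bigr)_+=2\int_z^\infty\mathbf 1_{x_p>y}\,\mathbf 1_{x_q>y}\,dy .
\]
This vanishes when $s\le0$, so $z$ may be allowed to run over all of $\R$. Finally,
\[
\alpha_p\overline{\alpha_q}\,e^{-s/m}=a_p\overline{a_q}\,e^{2(z-L)/m}.
\]
The two primes are now separated, and we obtain
\begin{equation}\label{I2}
\mathcal I_2=\frac4{m^2}\sumf_{k\ge1}\iint_{z<y}\phi\bigl(kY_0e^{-2z}\bigr)\,e^{2(z-L)/m}\,\Bigl|\sum_{x_p>y}\frac{a_p\chi_p(k)}{\sqrt p}\Bigr|^2dy\,dz .
\end{equation}

\subsection{Combining the estimates}
The integrand in \eqref{I2} is non-negative. We keep only the terms $k\le K$ and the triangle $L-2m<z<y<L-m$, which has area $m^2/2$. On this triangle the inner sum runs over the whole support of $a$. We also have
\[
e^{2(z-L)/m}\ge e^{-4},\qquad kY_0e^{-2z}\le KY_0R^4P^{-2}=1 .
\]
Since $\phi$ is decreasing, it follows that
\[
2e^{-4}\phi(1)\sumf_{k\le K}\Bigl|\sum_p\frac{a_p\chi_p(k)}{\sqrt p}\Bigr|^2\le\mathcal I_2\le\mathcal I_1+\mathcal I_2=\mathcal E .
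\]
The theorem now follows from \eqref{Ebound}. \qed

\section{Proof of Theorem \ref{thm-converse}}\label{sec-converse}

Write $A=A^++A^-$, where $A^\pm$ contains the primes $p\equiv\pm1\pmod4$. Then $A(-d)=A^+(d)-A^-(d)$, so
\[
|A(d)|^2+|A(-d)|^2=2|A^+(d)|^2+2|A^-(d)|^2 .
\]
We may therefore assume that $a$ is supported on a single class modulo $4$, and sum over positive $d$ only. The upper bound follows from \eqref{dyadic}.

For the lower bound, suppose first that $N\ge N_0$, where $N_0$ is a large absolute constant. Lemma \ref{lem-duality} with $Y=q$ and $Y'=p$ gives, for distinct primes in the support of $a$,
\[
\frac{S_{p,q}(q)}{\sqrt q}+\frac{S_{p,q}(p)}{\sqrt p}\ll N^{-3/2}.
\]
For $p=q$, the left side is at least $2p^{-1/2}\phi(1)\sum^\flat_{r<p}1\gg\sqrt N$. Put
\[
V(d)=\sum_q\frac{a_q\chi_q(d)}{\sqrt q}\,\phi\Bigl(\frac dq\Bigr).
\]
We multiply by $a_p\overline{a_q}$ and sum over $p$ and $q$. The terms with $p\ne q$ contribute $O(N^{-1/2}\|a\|^2)$. If $N_0$ is large enough, we deduce that
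\begin{equation}\label{lower}
\re\sumf_{d\ge1}A(d)\overline{V(d)}\ge c\sqrt N\,\|a\|^2
\end{equation}
with an absolute constant $c>0$.

To bound $V$, let $V(d;s)=\sum_qa_qq^{-1/2}(q/N)^s\chi_q(d)$. By \eqref{mellin},
\begin{align*}
V(d)&=\frac1{2\pi i}\int_{(3/2)}Z(s)\Bigl(\frac Nd\Bigr)^sV(d;s)\frac{ds}s\\
&=\phi(0)V(d;0)+\frac1{2\pi i}\int_{(-1)}Z(s)\Bigl(\frac Nd\Bigr)^sV(d;s)\frac{ds}s .
\end{align*}
Theorem \ref{thm-block} gives $\sum^\flat_{d\le K}|V(d;s)|^2\ll(1+K/N)\|a\|^2$, uniformly for $-1\le\re s\le3/2$. We use the second formula for $d\le N$ and the first for $d>N$. By Minkowski's inequality, for $K\ge N$,
\begin{equation}\label{Vbound}
\sumf_{d\le N}|V(d)|^2\ll\|a\|^2,\qquad\sumf_{K<d\le2K}|V(d)|^2\ll\Bigl(\frac NK\Bigr)^2\|a\|^2 .
\end{equation}
In particular, $\sum^\flat_{d\ge1}|V(d)|^2\ll\|a\|^2$.

Let $C\ge1$. We split the range $d>CN$ into intervals $(K,2K]$ with $K=2^lCN$. By \eqref{dyadic}, \eqref{Vbound} and the Cauchy--Schwarz inequality,
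\[
\sumf_{d>CN}|A(d)V(d)|\ll\sum_{l\ge0}\frac{(2^lCN)^{1/2}}{2^lC}\,\|a\|^2\ll C^{-1/2}\sqrt N\,\|a\|^2 .
\]
If $C$ is large enough, this is at most half of the right side of \eqref{lower}. Hence
\[
\sqrt N\,\|a\|^2\ll\sumf_{d\le CN}|A(d)V(d)|\ll\|a\|\Bigl(\,\sumf_{d\le CN}|A(d)|^2\Bigr)^{1/2},
\]
which is the required lower bound.

It remains to treat $N<N_0$. By Dirichlet's theorem, every pattern of signs $(\chi_p(d))_{p\le2N_0}$ is realised by some prime $d$. We enlarge $C$ so that every pattern is realised by a prime $d\le C$. The average of $|A(d)|^2$ over one representative of each pattern equals $\|a\|^2$, and the lower bound follows. \qed

\section{Averages over primes}\label{sec-cor}

We use the fact that a matrix and its transpose have the same operator norm.

\begin{proof}[Proof of Corollary \ref{cor-elliott}]
Set $c_d=0$ for $d>M$. For square-free $r$, put $c_r'=\sum_jc_{rj^2}$ and $c_r^*=\sum_j|c_{rj^2}|$. Then $|c_r'|\le c_r^*$, and
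\[
\sumf_r(c_r^*)^2=\sum_{d_1d_2=\square}|c_{d_1}c_{d_2}| .
\]
We have $\chi_p(rj^2)=\chi_p(r)$ unless $p\mid j$, and for $rj^2\le M$ the latter forces $r\le M/p^2$. Therefore
\[
\Bigl|\sum_{d\le M}c_d\chi_p(d)-\sumf_{r\le M}c_r'\chi_p(r)\Bigr|^2\le\Bigl(\,\sumf_{r\le M/p^2}c_r^*\Bigr)^2\le\frac M{p^2}\sumf_r(c_r^*)^2 .
\]
Summed over $p$, this is $O(M\sum^\flat_r(c_r^*)^2)$. The sum with coefficients $c_r'$ is bounded by the transpose of Theorem \ref{thm-upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-log}]
Let $R=\max(2,(X/M)^{1/3})$. Since $X/M\ge X^{\eps/(1+\eps)}$, the interval $(X,X^2]$ is covered by $O_\eps(1)$ intervals $(P/R,P]$ with $P=XR^l$ and $l\ge1$. For each of them,
\[
\frac{MR^4}P\le\frac{MR^3}X\le8 .
\]
The transpose of Theorem \ref{thm-block}, with $K=M$, bounds the contribution of each interval by $O(\sum^\flat_{d\le M}|c_d|^2)$.
\end{proof}

\end{document}
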